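# Encoding multiplication codes faster than the FFT

Claude

*Autonomous unpublished manuscript*

We construct asymptotically good multiplication codes whose encoders have size $n\,(\log\log n)^{3+o(1)}$, over fields of any fixed positive characteristic. We deduce multiplicative secret sharing schemes of the same cost, with one-bit shares. The main tool is a version of FFT doubling that is much cheaper than an FFT.

## 1. Introduction

The componentwise product of two Reed–Solomon codewords lies in another Reed–Solomon code, which still has a large distance. This *multiplication property* makes it possible to compute on encoded data. It underlies secure multiparty computation [1] and many probabilistic proof systems [23]. Algebraic geometry codes provide variants of it over alphabets of constant size [9, 7, 28].

Without this property, encoding is cheap. Spielman found good codes with encoders of linear size [31], and there are secret sharing schemes of linear cost [13, 12]. These constructions are not known to support multiplication. Whether a good multiplication code can have a linear-size encoder is an open problem, and the linear-time provers of [3, 29] are designed so as to do without one.

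The known multiplication codes are at best encoded by Fourier transforms. Define the *overhead* of an encoder as its number of field operations per message element. Reed–Solomon codes of length $n$ have overhead $O(\log n)$ on suitable point sets, also in characteristic two [22]. Couveignes and Gasnier obtained quasi-linear encoders for certain good algebraic geometry codes [11]. Two recent preprints lower the exponent of $\log n$ by $10^{-13}$ for the complex DFT [26] and by $2^{-182}$ for integer multiplication [27]. To our knowledge, no good multiplication code with overhead $(\log n)^{o(1)}$ was known. We achieve the overhead $O((\log\log n)^3\log\log\log n)$; see Table 1.

| | Alphabet size | Multiplication | Overhead |
|---|---|---|---|
| Reed–Solomon [22] | $n^{O(1)}$ | all powers | $O(\log n)$ |
| Spielman [31] | $2$ | not known | $O(1)$ |
| Corollary 10 | $n^{O(1)}$ | all powers | $(\log\log n)^{3+o(1)}$ |
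| Corollary 14 | $2$ | products of two messages | $(\log\log n)^{3+o(1)}$ |

**Table 1.** Encoders for codes of constant rate and constant relative distance.

In van der Hoeven's half-gcd algorithm [20], the recursive calls exchange tables of values, and "FFT doubling" extends a cached table to a new coset of evaluation points; see also [24]. In [20] this saves a constant factor, since each doubling still costs an FFT. We use a similar doubling step, in a dichotomic algorithm that passes tables of values from level to level, with two differences. First, our evaluation points are clustered power series. Doubling then has overhead polynomial in $\log\log n$ (Proposition 7). Secondly, the Galois symmetry of the points lets each round of doublings replace the length by about its square root. The recursion then has depth $O(\log\log n)$ (Proposition 8).

We first treat large alphabets, in section 4. There our codes match the rate, the distances of all powers, and the independence of Reed–Solomon codes, up to an arbitrarily small loss (Theorem 9 and Corollary 10). In section 5 we descend to the prime field. We share $\Omega(N)$ bits among $N$ players, who receive one bit each. Any $\Omega(N)$ players learn nothing, and the product of two secrets survives the loss of any $\Omega(N)$ players (Theorem 13).

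Several ingredients are borrowed. The points are torsion points of the Carlitz module [6], and our polynomial basis is that of additive FFTs [4, 22]. Carlitz torsion was used for coding in [18], and evaluation with multiplicities on curves in [30]. Our doubling step is an exact, non-archimedean form of the fast multipole method [17], which Dutt and Rokhlin used to change Fourier grids [14]. Resampling into a multidimensional transform is central to [19]. Cutting such a transform into lines goes back to Nussbaumer and Quandalle [25], and Galois symmetry also drives the Frobenius FFT [21]. The descent in section 5.3 is standard [10, 7, 8].

We fall short of linear size, so that question remains open. So do characteristic zero and fast error correction for our codes. Over the prime field, we bound the weight of those words in the square code whose information part is non-zero. This is what secret sharing requires, but it is weaker than the minimum distance bound that we prove for large alphabets.

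## 2. Preliminaries

### 2.1. The cost model

Throughout, $p$ is a fixed prime and $\mathbb K$ is a field of characteristic $p$. Implied constants may depend on $p$. The *cost* of a map is the number of operations in a straight-line program over $\mathbb K$ that computes it. Constants are part of the program. For $\mathbb K=\mathbb F_p$, the cost also bounds the Boolean circuit size, up to a constant factor.

Polynomials of degree $<d$ can be multiplied at cost $\mathsf M(d)=O(d\log d\log\log d)$ [5]. We fix a precision $P\geqslant16$ and set
$$\mathbb S:=\mathbb K[x]/(x^P).$$
By Kronecker substitution, polynomials of degree $<d$ over $\mathbb S$ can be multiplied at cost $O(\mathsf M(dP))$. The tree algorithms of [16, chapter 10] work over any commutative ring. Hence each of the following tasks costs $O(\mathsf M(P^2)\log P)$:

- evaluating a polynomial in $\mathbb S[y]$ of degree $<P$ at $P$ points of $\mathbb S$;
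- expanding a sum of $P$ fractions $f/(1-\eta y)$, with $f,\eta\in\mathbb S$, modulo $y^P$.

We write $*$ for componentwise products. Given a $\mathbb K$-subspace $C\subseteq\mathbb S^n$, we denote by $C^{*j}$ the $\mathbb K$-span of all products of $j$ words of $C$.

### 2.2. Convolutions in characteristic $p$

The following lemma uses the ranked transform of [2].

**LEMMA 1.** *The convolution of two functions $\mathbb F_p^k\to\mathbb S$ costs $O(p^k(k^2P+\mathsf M(kP)))$.*

**Proof.** The group algebra is $\mathbb S[\epsilon_1,\ldots,\epsilon_k]/(\epsilon_1^p,\ldots,\epsilon_k^p)$, where $1+\epsilon_i$ is the $i$-th generator of the group. Changing basis one variable at a time costs $O(kp^kP)$.

Split the operands into their $O(k)$ homogeneous components $f_i$ and $g_j$. Replacing $\epsilon_t^p$ by $\epsilon_t$ lowers the degree. The component of degree $d$ of the product is therefore the part of degree $d$ of $\sum_{i+j=d}f_ig_j$, reduced modulo all $\epsilon_t^p-\epsilon_t$. Modulo these relations, multiplication is pointwise on $\mathbb F_p^k$. So we evaluate all components on $\mathbb F_p^k$, multiply $\sum f_iy^i$ by $\sum g_jy^j$ at each point, and interpolate. Each of the $O(k)$ evaluations and interpolations costs $O(kp^kP)$. □

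## 3. The Carlitz tower

### 3.1. Definition and basic properties

Let $\mathcal O:=\mathbb F_p[[x]]$, let $\operatorname{val}$ be the valuation in $x$, and let
$$\varphi(z):=\frac{z^p-z}{x}.$$
Up to a scaling of $z$, this is the Carlitz polynomial $z^p+tz$ with $t=-1/x$. It defines an $\mathbb F_p$-linear map $\mathcal O\to\mathcal O$ with kernel $\mathbb F_p$. We write $\varphi^i$ for its iterates. We put $z_i:=\varphi^i(z)$, and similarly $b_i:=\varphi^i(b)$ for $b\in\mathcal O$. For $\ell\geqslant1$ and $w\in\mathcal O$, define
$$X_\ell(w):=\{b\in\mathcal O:b_\ell=w\},\qquad G_\ell:=X_\ell(0),\qquad X_\ell:=X_\ell(1).$$
For $a\in\{0,\ldots,p-1\}^\ell$, the polynomial
$$m_a:=z_0^{a_0}\cdots z_{\ell-1}^{a_{\ell-1}}$$
has degree $\sum a_ip^i<p^\ell$ in $z$. Let $B_\ell$ and $\hat B_\ell$ be the free modules spanned by the $m_a$ over $\mathbb K[x]$ and $\mathbb K[[x]]$, respectively.

**LEMMA 2.** *Let $w\in\mathcal O$.*

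a) *The set $X_\ell(w)$ is a coset of $G_\ell$ and a complete system of residues of $\mathcal O$ modulo $x^\ell$.*

b) *Evaluation $\hat B_\ell\to\mathbb K[[x]]^{X_\ell(w)}$ is an isomorphism.*

**Proof.** By Hensel's lemma, $z^p-z=xw$ has exactly one solution in each residue class of $\mathcal O$ modulo $x$. By induction, $b\mapsto(b_0,\ldots,b_{\ell-1})\bmod x$ is a bijection $X_\ell(w)\to\mathbb F_p^\ell$. Modulo $x$, the evaluation matrix is thus a tensor power of the Vandermonde matrix of $\mathbb F_p$. This proves (b).

If $b\neq0$ and $\operatorname{val}b\geqslant\ell$, then
$$\operatorname{val}b_\ell=\operatorname{val}b-\ell.\tag{1}$$
Non-zero elements of $G_\ell$ therefore have valuation $<\ell$. Since $|X_\ell(w)|=p^\ell$, we obtain (a). □

We identify $F\in\hat B_\ell$ with its *table* $(F(b))_{b\in X_\ell}$. We give $x$ the *weight* $1$ and each $z_i$ the weight $1/(p-1)$. For $F\in B_\ell$, let $\|F\|$ be the largest weight of a term $x^im_a$ that occurs in $F$. Note that $\|m_a\|\leqslant\ell$.

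**LEMMA 3.** *Any polynomial expression of weight $\leqslant\omega$ in $x,z_0,\ldots,z_{\ell-1}$ coincides on $X_\ell$ with a unique $F\in B_\ell$, and $\|F\|\leqslant\omega$. The same holds on a product $X_r\times X_s$, with two sets of variables.*

**Proof.** Apply the rules $z_i^p\to z_i+xz_{i+1}$ and $z_\ell\to1$, which are valid on $X_\ell$. They lower the total degree in the $z_i$ and never raise the weight. Uniqueness follows from Lemma 2. □

In particular, $B_\ell$ is a ring for the componentwise product of tables, and $\|F*F'\|\leqslant\|F\|+\|F'\|$.

**LEMMA 4.** *On $X_\ell\times X_\ell$, the following expression of weight $\ell$ is the indicator function of the diagonal:*
$$\Delta_\ell(z,z'):=\prod_{i<\ell}\bigl(1-(z_i-z_i')^{p-1}\bigr).$$

**Proof.** Clearly $\Delta_\ell(b,b)=1$. If $b\neq b'$, take the largest $i<\ell$ with $b_i\neq b_i'$. Then $\varphi(b_i-b_i')=0$, so $b_i-b_i'\in\mathbb F_p\setminus\{0\}$ and the $i$-th factor vanishes. □

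**Example 5.** Let $p=2$. Modulo $x^6$, we have $X_1=\{\zeta,\zeta+1\}$ with $\zeta=x+x^2+x^4$. The set $X_2$ consists of the two cosets
$$X_1(\zeta)=x^2+x^3+x^4+x^5+\mathbb F_2,\qquad X_1(\zeta+1)=x+x^3+x^5+\mathbb F_2.$$

### 3.2. Counting zeros

**LEMMA 6.** *If $F\in B_\ell$ is non-zero, then $\sum_{b\in X_\ell}\operatorname{val}F(b)\leqslant p^\ell\,\|F\|$.*

**Proof.** Let $b\in X_\ell$ and extend the degree valuation of $\mathbb K(x)$ to $\mathbb K(x,b)$. From $b_\ell=1$ and $b_i^p-b_i=xb_{i+1}$, descending induction gives $p\deg b_i=1+\deg b_{i+1}$. Hence $\deg b=p^{-1}+\cdots+p^{-\ell}$, which has denominator $p^\ell$ in lowest terms. So $b$ has degree at least $p^\ell$ over $\mathbb K(x)$. As $\deg_zF<p^\ell$, we get $F(b)\neq0$.

By Lemma 2, the non-zero product $\prod_bF(b)$ is the determinant of multiplication by $F$ on $B_\ell$. The entry $(a',a)$ of this matrix is a polynomial of degree at most $\|F\|+\|m_a\|-\|m_{a'}\|$. The determinant thus has degree at most $p^\ell\|F\|$, and this also bounds its valuation. □

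## 4. The case of large alphabets

Our encoder receives a table modulo $x^E$ and extends it to a table modulo $x^P$ of an element of $B_\ell$ of small weight. The obvious method is to interpolate in the basis $(m_a)$, truncate the coefficients, and evaluate again. This takes FFTs with $\ell$ levels. We will replace the coefficients by other polynomial coordinates that are much cheaper to reach. Throughout this section, $\ell\leqslant P$.

### 4.1. Fast doubling

Let $w\neq w'$ be in $\mathcal O$. We wish to pass from the values of $F\in\hat B_\ell$ on $X_\ell(w)$ to its values on $X_\ell(w')$. Fix $b\in X_\ell(w)$. By Lemma 2, there is a $\delta\in X_\ell(w'-w)$ with $\operatorname{val}\delta\geqslant\ell$. The derivative of $\varphi^\ell$ is the constant $(-x)^{-\ell}$. For $a\in G_\ell$, Lagrange's formula therefore reads
$$F(b+\delta+a)=\sum_{a'\in G_\ell}\kappa(a-a')\,F(b+a'),\qquad\kappa(a):=\frac{c}{\delta+a},\qquad c:=(-x)^\ell(w'-w).\tag{2}$$
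We have $\operatorname{val}\delta=\operatorname{val}c$ by (1), and $\operatorname{val}(\delta+a)<\ell$ for $a\neq0$. So $\kappa$ takes its values in $\mathcal O$, and (2) can be reduced modulo $x^P$.

Now set
$$k:=\min(\ell,\lceil4\log_pP\rceil),\qquad j:=\ell-k,\qquad H:=\{h\in G_\ell:\operatorname{val}h\geqslant j\}.$$
By Lemma 2, $H$ has dimension $k$ over $\mathbb F_p$. Choose $W$ with $G_\ell=W\oplus H$, and let $\eta(h):=h/x^j\in\mathcal O$ for $h\in H$. A non-zero $u\in W$ has $\operatorname{val}(\delta+u)\leqslant j-1$. For such $u$ we may expand
$$\kappa(u+h)=\sum_{i\geqslant0}\gamma_i(u)\,\eta(h)^i,\qquad\gamma_i(u):=\frac{c\,(-x^j)^i}{(\delta+u)^{i+1}}.\tag{3}$$
Here $\operatorname{val}\gamma_i(u)\geqslant\ell+ij-(i+1)(j-1)\geqslant i$. Modulo $x^P$, the expansion is thus exact after $P$ terms. We put $\gamma_i(0):=0$ and write $\star$ for convolution on $W$.

---

**Algorithm 1**

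**Input:** $f(a)=F(b+a)\bmod x^P$ for all $a\in G_\ell$

**Output:** $g(a)=F(b+\delta+a)\bmod x^P$ for all $a\in G_\ell$

1. For $u\in W$ and $h\in H$, compute $g(u+h):=\sum_{h'\in H}\kappa(h-h')f(u+h')$. If $W=0$, then return $g$
2. For $u\in W$ and $i<P$, compute $\alpha_i(u):=\sum_{h\in H}\eta(h)^if(u+h)$
3. For $i<P$, compute $\beta_i:=\sum_{i'<P-i}(-1)^{i'}\binom{i+i'}{i}\,\gamma_{i+i'}\star\alpha_{i'}$
4. Add $\sum_{i<P}\beta_i(u)\,\eta(h)^i$ to each $g(u+h)$ and return $g$

---

**PROPOSITION 7.** *Algorithm 1 is correct and costs $O(p^\ell P\log^2P\log\log P)$.*

**Proof.** Write $a=u+h$ and $a'=u'+h'$ in (2). Step 1 accounts for the terms with $u'=u$. By (3), the other terms add up to
$$\sum_{u',h'}\ \sum_{i<P}\gamma_i(u-u')\,(\eta(h)-\eta(h'))^i\,f(u'+h')$$
modulo $x^P$. By the binomial theorem, this is the quantity added in step 4.

Step 1 consists of $p^j$ convolutions on $H$. Since $k=O(\log P)$, Lemma 1 gives the stated bound for it. For the remaining steps we have $p^k\geqslant P^4$.

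The $\alpha_i(u)$ are the first $P$ coefficients of $\sum_hf(u+h)/(1-\eta(h)y)$, and step 4 evaluates polynomials of degree $<P$. Cut $H$ into batches of at most $P$ points. By section 2.1, steps 2 and 4 cost $O((p^\ell/P)\,\mathsf M(P^2)\log P)$, which is within the bound.

Step 3 performs at most $P^2$ convolutions on $W$. Each costs $O(p^jP^3)$, because $j\leqslant P$. Since $p^j\leqslant p^\ell/P^4$, their total cost is $O(p^\ell P)$. □

### 4.2. A dichotomic change of coordinates

Let $\ell\geqslant2$, $r:=\lfloor\ell/2\rfloor$ and $s:=\ell-r$. Every $F\in\hat B_\ell$ can be written uniquely as
$$F(z)=\tilde F(z,\varphi^r(z)),\qquad\tilde F\in\hat B_r\otimes\hat B_s.$$
One obtains $\tilde F$ by renaming $z_r,\ldots,z_{\ell-1}$, which preserves weights. The set $X_\ell$ is the disjoint union of the cosets $X_r(w)$ with $w\in X_s$. On $X_r(w)$, the polynomial $F$ agrees with $\tilde F(\cdot,w)\in\hat B_r$. Algorithm 1 therefore converts the table of $F$ into the table of $\tilde F$ on $X_r\times X_s$, and back.

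We next cut $X_r\times X_s$ into copies of $X_s$. For $u\in\mathbb F_p^r$ and $w\in X_s$, let
$$\psi_u(w):=w_{s-r}+u_1w_{s-r+1}+\cdots+u_rw_s.$$
We have $w_s=1$ and $w_i=0$ for $i>s$. This has three consequences.

- We have $\varphi^r(\psi_u(w))=1$, so $\psi_u(w)\in X_r$.
- For fixed $w$, the map $u\mapsto\psi_u(w)$ is a bijection $\mathbb F_p^r\to X_r$. Indeed, if $u$ and $u'$ first differ at index $i$, then $\varphi^{r-i}(\psi_u(w)-\psi_{u'}(w))=u_i-u_i'\neq0$.
- For fixed $u$ and $i$, the value $\varphi^i(\psi_u(w))$ is an affine function of $w_0,\ldots,w_{s-1}$ with coefficients in $\mathbb F_p$. Its weight is at most $1/(p-1)$.

The following algorithm, read with exact power series, defines a $\mathbb K[[x]]$-linear map $T_\ell:\hat B_\ell\to\mathbb K[[x]]^{p^\ell}$. We run it modulo $x^P$.

---

**Algorithm 2**

**Input:** the table of $F\in\hat B_\ell$

**Output:** $T_\ell(F)$

1. If $\ell=1$, then interpolate and return the coefficients of $F$ in the basis $1,z,\ldots,z^{p-1}$
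2. For each $w\in X_s$, move the values of $\tilde F(\cdot,w)$ from $X_r(w)$ to $X_r$ using Algorithm 1
3. Rearrange the result into the tables $F_u(w):=\tilde F(\psi_u(w),w)$ on $X_s$, for $u\in\mathbb F_p^r$
4. Recursively compute and return $(T_s(F_u))_{u\in\mathbb F_p^r}$

---

The degree of a vector of polynomials is the largest degree of its entries.

**PROPOSITION 8.** *The map $T_\ell$ is an isomorphism and sends $B_\ell$ onto $\mathbb K[x]^{p^\ell}$. For $F\in B_\ell$, we have*
$$\deg T_\ell(F)\leqslant\|F\|\leqslant\deg T_\ell(F)+\ell.\tag{4}$$
*Modulo $x^P$, both $T_\ell$ and $T_\ell^{-1}$ cost $O(p^\ell P\log^3P\log\log P)$.*

**Proof.** Every step is invertible over $\mathbb K[[x]]$. The inverse of step 2 is another application of Algorithm 1, and step 3 is a permutation. The recursion has depth $O(\log\ell)=O(\log P)$, and each level handles $p^\ell$ values. Proposition 7 now gives the cost.

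We prove the other assertions by induction on $\ell$. They are clear for $\ell=1$. Let $\ell\geqslant2$ and $F\in B_\ell$. Substituting $\psi_u(w)$ for the first argument of $\tilde F$ does not raise the weight. By Lemma 3, we get $F_u\in B_s$ and $\|F_u\|\leqslant\|F\|$. By induction, $T_\ell(F)$ is a vector of polynomials of degree at most $\|F\|$.

Conversely, assume that $T_\ell(F)$ is a vector of polynomials of degree $d$. By induction, $F_u\in B_s$ and $\|F_u\|\leqslant d+s$ for all $u$. By Lemma 4, the identity
$$\tilde F(z,w)=\sum_{u\in\mathbb F_p^r}F_u(w)\,\Delta_r(z,\psi_u(w))$$
holds on $X_r\times X_s$. Its right-hand side has weight at most $d+s+r$. Lemma 3 shows that $\tilde F\in B_r\otimes B_s$, with the same bound on its weight. Hence $F\in B_\ell$ and $\|F\|\leqslant d+\ell$. □

### 4.3. The codes

Let $n:=p^\ell$ and $1\leqslant E\leqslant P$. We define
$$V_E:=\{F\in B_\ell:\deg T_\ell(F)<E\},\qquad C_E:=\{(F(b)\bmod x^P)_{b\in X_\ell}:F\in V_E\}\subseteq\mathbb S^n.$$
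By (4), the space $V_E$ contains all $F$ with $\|F\|<E$, and its elements satisfy $\|F\|<E+\ell$.

---

**Algorithm 3**

**Input:** a message $a\in(\mathbb K[x]/(x^E))^n$

**Output:** the unique word of $C_E$ that reduces to $a$ modulo $x^E$

1. Lift $a$ arbitrarily to $\mathbb S^n$ and compute $v:=T_\ell(a)\operatorname{rem}x^E$
2. Return $T_\ell^{-1}(v)\bmod x^P$

---

**THEOREM 9.** *The code $C_E$ has dimension $En$ over $\mathbb K$. Algorithm 3 is a systematic encoder for it, of cost $O(nP\log^3P\log\log P)$. Moreover:*

a) *For every $j\geqslant1$, each non-zero word of $C_E^{*j}$ has more than $(1-j(E+\ell)/P)\,n$ non-zero symbols.*

b) *For every $I\subseteq X_\ell$ with $|I|\leqslant(E-2\ell)\,n/P$, the projection $C_E\to\mathbb S^I$ is surjective.*

**Proof.** The map $T_\ell$ induces a bijection modulo $x^E$. So each message is the reduction of exactly one table in $V_E$, and Algorithm 3 computes this table modulo $x^P$. The cost follows from Proposition 8.

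A non-zero word of $C_E^{*j}$ is the reduction of a non-zero $F\in B_\ell$ with $\|F\|<j(E+\ell)$. Each zero symbol contributes at least $P$ to the sum in Lemma 6. This proves (a).

Assume that (b) fails, so that some non-zero $\mathbb K$-linear form on $\mathbb S^I$ vanishes on the projection. This form is the coefficient of $x^{P-1}$ in $\sum_b\theta(b)F(b)$, for some non-zero $\theta\in\mathbb S^{X_\ell}$ supported on $I$. Write $\Delta_\ell(z,z')=\sum_am_a(z)D_a(z')$, where $D_a\in B_\ell$ and $\|D_a\|\leqslant\ell$. By Lemma 4,
$$\theta(b')=\sum_ac_aD_a(b'),\qquad c_a:=\sum_b\theta(b)\,m_a(b)\in\mathbb S.$$
For $i<E-\ell$, we have $x^im_a\in V_E$, so the coefficient of $x^{P-1-i}$ in $c_a$ vanishes. Each $c_a$ is thus represented by a polynomial of degree $<P-E+\ell$. With these representatives, $\Theta:=\sum_ac_aD_a\in B_\ell$ satisfies $\|\Theta\|<P-E+2\ell$. Its table reduces to $\theta$, so $\Theta\neq0$ and
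$$\sum_b\operatorname{val}\Theta(b)\geqslant(n-|I|)\,P\geqslant(P-E+2\ell)\,n>n\,\|\Theta\|.$$
This contradicts Lemma 6. □

**COROLLARY 10.** *Fix $\rho,\varepsilon\in(0,1)$. For every sufficiently large power $n$ of $p$, there is a $\mathbb K$-linear code of length $n$ over $\mathbb K[x]/(x^P)$, with $P=O(\log n)$, that has the following properties. Its rate is at least $\rho$. Its $j$-th power has relative distance at least $1-j(\rho+\varepsilon)$, for all $j$. Any $(\rho-\varepsilon)n$ of its symbols can be prescribed freely. It has a systematic encoder with overhead $O((\log\log n)^3\log\log\log n)$.*

**Proof.** Take $P=\lceil2\ell/\varepsilon\rceil$ and $E=\lceil\rho P\rceil$. □

## 5. The case of small alphabets

From now on $\mathbb K$ is finite, and costs are counted over $\mathbb F_p$.

### 5.1. Multiplicative sharing schemes

Let $A$ and $\Sigma$ be finite commutative $\mathbb F_p$-algebras. A *scheme* for $A$ with $N$ shares in $\Sigma$ is an $\mathbb F_p$-linear map $\sigma:A\times\mathbb F_p^m\to\Sigma^N$. To share a secret $a\in A$, one draws $\rho\in\mathbb F_p^m$ uniformly and computes $\sigma(a,\rho)$. Let $u,d>0$ be real numbers.

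- The scheme is *$u$-private* if the joint distribution of any set of fewer than $u$ shares does not depend on $a$.
- The scheme is *$d$-robust* if $\sum_ia_ia_i'=0$ whenever a finite sum $\sum_i\sigma(a_i,\rho_i)*\sigma(a_i',\rho_i')$ has fewer than $d$ non-zero entries.

In a $d$-robust scheme, $aa'$ is a linear function of $\sigma(a,\rho)*\sigma(a',\rho')$. This remains true after deleting any given set of fewer than $d$ entries. The *cost* of a scheme is the cost of $\sigma$ plus the cost of a linear map that recovers $aa'$ from all $N$ entries. Multiplying by a fixed sharing of $1$, one may recover $a$ itself in the same way.

An *embedding* $A\to\Sigma$ is a $1$-robust scheme with one share and no randomness. It is trivially $1$-private. Applied componentwise, it yields an embedding $A^k\to\Sigma^k$.

Two schemes are *composed* by sharing each share of the first one with the second one, using independent randomness. Products are recovered in the opposite order.

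**LEMMA 11.** *The composition of a $u$-private, $d$-robust scheme with a $u'$-private, $d'$-robust scheme is $uu'$-private and $dd'$-robust.*

**Proof.** Group the final shares into blocks, one for each intermediate share. Given fewer than $uu'$ final shares, fewer than $u$ blocks contain at least $u'$ of them. The shares seen in the other blocks are independent of everything else. So the view is a random function of fewer than $u$ intermediate shares, and its distribution does not depend on the secret.

If a sum of products has fewer than $dd'$ non-zero entries, then fewer than $d$ blocks contain at least $d'$ of them. For every other block, the corresponding sum of products of intermediate shares vanishes. The sum of products of the secrets therefore vanishes as well. □

### 5.2. The outer scheme

Let $n=p^\ell$, $P:=32\ell$ and $\mu:=1+x^{4\ell}$. Given $a\in(\mathbb K[x]/(x^\ell))^n$, let $F_a\in V_\ell$ be the element whose table reduces to $a$. We draw $R\in V_{3\ell}$ uniformly, and take as shares the table of
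$$F:=F_a+\mu R$$
modulo $x^P$.

**PROPOSITION 12.** *This scheme is $(n/32)$-private and $(n/2)$-robust. It costs $O([\mathbb K:\mathbb F_p]\,nP\log^3P\log\log P)$.*

**Proof.** By Theorem 9(b) with $E=3\ell$, any $n/32$ or fewer symbols of $R$ are uniformly distributed. As $\mu$ is a unit in $\mathbb S$, the same holds for the shares.

Consider sharings $F_i$ of $a_i$ and $F_i'$ of $a_i'$, and let
$$\Pi:=\sum_iF_i*F_i',\qquad\Pi_0:=\sum_iF_{a_i}*F_{a_i'}.$$
We have $\|F_a\|<2\ell$ and $\|F\|<8\ell$, so $\|\Pi_0\|<4\ell$ and $\|\Pi\|<16\ell$. Furthermore, $\Pi-\Pi_0\in\mu B_\ell$. Since $T_\ell$ is $\mathbb K[x]$-linear, (4) yields
$$T_\ell(\Pi_0)=T_\ell(\Pi)\operatorname{rem}\mu.\tag{5}$$
The table of $\Pi_0$ reduces to $\sum_ia_ia_i'$ modulo $x^\ell$. If this sum is non-zero, then $\Pi\neq0$ by (5). By Lemma 6, fewer than $n/2$ symbols of $\Pi$ then vanish modulo $x^P$. This proves robustness.

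To share $a$, we compute $T_\ell(F_a)$ as in step 1 of Algorithm 3. We add $\mu$ times a random vector of degree $<3\ell$ and apply $T_\ell^{-1}$. To recover a product, we apply $T_\ell$ modulo $x^P$, which gives $T_\ell(\Pi)$ exactly, because its degree is $<P$. We then use (5), apply $T_\ell^{-1}$, and reduce modulo $x^\ell$.

All these maps are defined over $\mathbb F_p$. They can thus be applied separately to each coordinate of $\mathbb K$ in a basis over $\mathbb F_p$, and Proposition 8 gives the cost. □

### 5.3. Descent to the prime field

Fix a finite field $Q$ of characteristic $p$ whose order is a square at least $144$. We use three known facts about algebraic curves over $Q$.

- There is a sequence of curves whose genera tend to infinity, with bounded consecutive ratios, and each of which has at least $10g$ rational points, where $g$ is its genus [15].
- A curve of genus $g$ has a place of degree $e$ whenever $2g+1\leqslant|Q|^{(e-1)/2}(|Q|^{1/2}-1)$ [32, Corollary 5.2.10].
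- Let $\mathcal L(d)$ be the space of functions with a pole of order at most $d$ at a fixed rational point, and no other poles. The places where a non-zero element of $\mathcal L(d)$ vanishes have total degree at most $d$. By Riemann–Roch, evaluation of $\mathcal L(d)$ at distinct other places of total degree at most $d-2g+1$ is surjective.

**THEOREM 13.** *There is a constant $c>0$ with the following property. For all sufficiently large $N$, there is a scheme for $\mathbb F_p^k$ with $k\geqslant cN$ and with $N$ shares in $\mathbb F_p$ that is $cN$-private and $cN$-robust, and whose cost is*
$$O(N(\log\log N)^3\log\log\log N).$$

**Proof.** Take $\ell$ large, $n=p^\ell$ and $P=32\ell$. Let $\mathbb K$ be the smallest extension of $Q$ with $|\mathbb K|>8P$. Its degree $e$ over $Q$ is $\Theta(\log P)$. Choose two curves in the above sequence, with genera $g,g'=\Theta(e)$ such that $6g'<e\leqslant g$. On each of them, choose a place of degree $e$ and identify its residue field with $\mathbb K$. We compose the following six schemes.

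1. *An embedding $\mathbb F_p^{g'}\to\mathbb K$.* On the curve of genus $g'$, choose linearly a function in $\mathcal L(3g')$ with the given values at $g'$ rational points. Evaluate it at the place of degree $e$. A sum of products lies in $\mathcal L(6g')$, so it is zero if it vanishes at that place.

2. *An embedding $\mathbb K^{\lceil\ell/2\rceil}\to\mathbb K[x]/(x^\ell)$.* Interpolate at $\lceil\ell/2\rceil$ points. Products of two interpolants have degree $<\ell$.

3. *The outer scheme*, for $(\mathbb K[x]/(x^\ell))^n$, with $n$ shares in $\mathbb S$.

4. *A scheme for $\mathbb S$ with $8P$ shares in $\mathbb K$.* Lift the secret to a random polynomial of degree $<2P$ and evaluate it at $8P$ distinct non-zero points. Any $P$ shares are uniform, and products have degree $<4P$. So the scheme is $P$-private and $4P$-robust.

5. *A scheme for $\mathbb K$ with $9g$ shares in $Q$.* On the curve of genus $g$, draw a random function in $\mathcal L(4g)$ whose value at the place of degree $e$ is the secret. Evaluate it at $9g$ rational points. Since $e+g\leqslant2g$, any $g$ shares are uniform. Products lie in $\mathcal L(8g)$. So the scheme is $g$-private and $g$-robust.

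6. *A scheme for $Q$ with $O(1)$ shares in $\mathbb F_p$.* Output the coordinates $y_i$ of the secret in a basis, and all sums $y_i+y_j$ with $i<j$. The products of shares determine linearly all $y_iy_i'$ and $y_iy_j'+y_jy_i'$, and hence the product in $Q$. So the scheme is $1$-robust, and trivially $1$-private.

The two embeddings are applied componentwise. The composition is a scheme for $\mathbb F_p^k$ with $k=g'\lceil\ell/2\rceil n$, and it has $N=\Theta(gPn)$ shares. Thus $k=\Theta(N)$. By Lemma 11 and Proposition 12, it is $(gPn/32)$-private and $2gPn$-robust.

It remains to bound the cost of sharing and of recovering products.

- Schemes 1 and 5 are given by matrices of size $O(e)\times O(e)$. Each is used $O(Pn)$ times, for a total cost of $O(Ne)$.
- Schemes 2 and 4 are each used $n$ times. One use takes $O(\mathsf M(P)\log P)$ operations in $\mathbb K$, each of cost $O(e^2)$. The total is $O(N\log^3P\log\log P)$.
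- Scheme 3 has the same bound, by Proposition 12.
- Scheme 6 costs $O(N)$ in total.

Since $P=\Theta(\log N)$, this gives the stated cost. Finally, the values of $N$ for consecutive $\ell$ have bounded ratios. We reach the other large values of $N$ by appending shares equal to zero and decreasing $c$. □

**COROLLARY 14.** *There is a constant $c'>0$ such that, for every sufficiently large $n$, some linear code $C\subseteq\mathbb F_p^n$ has the following properties. Its rate and relative distance are at least $c'$. Each word of $C^{*2}$ that is non-zero on the information positions has at least $c'n$ non-zero entries. It has a systematic encoder that is a Boolean circuit of size $O(n(\log\log n)^3\log\log\log n)$.*

**Proof.** Take $\sigma$ from Theorem 13 with $N=\lfloor n/2\rfloor$. Note that $k\leqslant N$, since the shares determine the secret. Encode $a$ as $(a,\sigma(a,0))$, padded with zeros. The assertion about $C^{*2}$ is robustness. If $a\neq0$, then $a*a\neq0$, so $\sigma(a,0)*\sigma(a,0)$ has at least $cN$ non-zero entries. The same then holds for $\sigma(a,0)$. □

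**Remark 15.** The circuits can be constructed in polynomial time. The constants in section 4 are given by Hensel lifting and explicit formulas. Schemes 1 and 5 have size $O(\log\log N)$, so an exhaustive search finds schemes with the same parameters in time $N^{o(1)}$.
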